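# Least Area Bounded by Twice a Curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a closed oriented curve in Euclidean space. It has been known since 1963 that the least area of an oriented surface with boundary $2\Gamma$ can be smaller than twice the least area bounded by $\Gamma$. We show that it can be an arbitrarily small fraction of the least area bounded by $\Gamma$, if the dimension of the space is large. In particular, the constant in R. Young's inequality between the two areas cannot be chosen independently of the dimension. We also prove the analogous statement for two-dimensional homology classes of flat tori, where the ratio decays like a power of the dimension.

## 1. Introduction

Plateau's problem assigns to an integral $1$-cycle $\Gamma$ in $\mathbb R^N$ its filling area $A(\Gamma)$, the least mass of an integral $2$-current with boundary $\Gamma$. Two copies of a filling of $\Gamma$ fill $2\Gamma$, so $A(2\Gamma)\le 2A(\Gamma)$, and for $N\le3$ equality holds. L. C. Young [Y1] found a curve on a Klein bottle in $\mathbb R^4$ for which the inequality is strict. Further examples are due to Morgan [M] and White [W].

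How small can the ratio $A(2\Gamma)/A(\Gamma)$ be? For the history of this problem see [Br], [BM] and [Y2]. The strongest general result is the theorem of R. Young [Y2] that
$$A(\Gamma)\le C_N\,A(2\Gamma).$$
Its proof uses uniform rectifiability and gives a constant depending on $N$. This leaves open whether the ratio has an absolute positive lower bound. To our knowledge, no curve with $A(2\Gamma)<A(\Gamma)$ was known in any Euclidean space.

Our main result (Theorem 4.2) says that there is no such bound. For every large $N$ there is a smooth embedded closed curve $\Gamma\subset\mathbb R^N$ with
$$A(2\Gamma)\le \frac{C}{\log\log N}\,A(\Gamma),$$
where $C$ is absolute.

One can ask the same question for the least area $M(\alpha)$ in an integral homology class $\alpha$ of a Riemannian manifold. If the metric may be chosen freely, then the gap between least area and the stable norm $\lim M(k\alpha)/k$ can be arbitrarily large. See Almgren's example in [F2] and the work of Liu [Li]. Lawson [La] showed that a gap occurs even in flat tori. We shall exhibit flat $n$-tori with $M(2\alpha)\le Cn^{-1/2}(\log n)^2M(\alpha)$ (Theorem 5.1).

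The plan of the paper is as follows. In Section 2 we construct non-orientable surfaces $X$ with no short essential loops. They carry a homology class of order $2$ all of whose representatives have length comparable to the area of $X$.

In Section 3 we map $X$ to Euclidean space so that, up to a large scale, distances are replaced by their square roots. Here it is essential that $X$ is a homology cover. Such covers were used to embed graphs in Hilbert space by Arzhantseva, Guentner and Špakula [AGS] and by Khukhro [K]. Their arguments use the fact that each edge of a graph defines a cocycle. On a surface we use a heat kernel instead.

Section 4 contains the area estimate. Every dyadic range of distances from $X$ contributes a fixed multiple of the area of $X$ to any filling. Section 5, which is independent of the others, treats flat tori.

Throughout, $c,c_0,c_1,C$ denote positive absolute constants, and $c,C$ may change from line to line. For currents we refer to [F1].

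## 2. A long cycle of order two

### 2.1. Construction of $Y$

Let $W$ be the group generated by the reflections $s_1,\dots,s_5$ in the sides of a regular right-angled hyperbolic pentagon. Let $B$ be the symmetric form on $\mathbb Z^5$ given by
$$B(e_i,e_i)=1,\qquad B(e_i,e_{i\pm1})=0,\qquad B(e_i,e_{i\pm2})=-1,$$
with indices modulo $5$. It has signature $(4,1)$ and determinant $-1$. The geometric representation $\rho:W\to \mathrm{GL}_5(\mathbb Z)$ sends $s_i$ to the $B$-reflection in $e_i$, and it is faithful. Let $\rho_p$ be its reduction modulo a prime $p$. We use three published results.

1. The geometric representation of an irreducible Coxeter group with nondegenerate indefinite form is Zariski dense in the orthogonal group [BH]. This applies to $\rho$.
2. By strong approximation [N], for all large $p$ the group $\rho_p(W)$ therefore contains the kernel $\Omega_5(\mathbb F_p)$ of the spinor norm on $\mathrm{SO}(B,\mathbb F_p)$.
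3. Suppose that the Zariski closure of a finitely generated subgroup of $\mathrm{GL}_d(\mathbb Z)$ has perfect identity component. Then the Cayley graphs of its reductions modulo primes, for a fixed generating set, have a uniform spectral gap [SV].

From now on $p\equiv1 \pmod 4$ is a large prime. The element $-\rho_p(s_1)$ has determinant $1$. Its spinor norm is $\det B=-1$, which is a square modulo $p$. Hence $-I\in\rho_p(W)$. We put
$$Y=\mathbb H^2/\rho_p^{-1}\{\pm I\},\qquad Y^+=\mathbb H^2/\ker\rho_p .$$

The entries of $\rho(w)$ grow at most exponentially with the word length of $w$. Also $-I\notin\rho(W)$, since $W$ has trivial centre. So the normal subgroup $\rho_p^{-1}\{\pm I\}$ has no nontrivial element of length less than $c\log p$. In particular it acts freely. Thus $Y$ is a closed surface tiled by pentagons, and there is an integer $h=\lfloor c\log p\rfloor$ such that
$$\text{every closed edge path in $Y$ of length less than $h$ is contractible.}\tag{1}$$
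Since $\det(-I)=-1$, the surface $Y$ is non-orientable and $Y^+$ is its orientation cover.

Let $m$ be the number of pentagons of $Y^+$, so that $p\le m\le p^{25}$. The dual graph of $Y^+$ is the Cayley graph of $\rho_p(W)$. We denote an edge by the pair $uv$ of pentagons which it separates. By the third result above there is $\eta\in(0,1)$, independent of $p$, such that
$$\sum_{uv}|g(u)-g(v)|^2\ \ge\ \eta\sum_u|g(u)-\bar g|^2\tag{2}$$
for every complex function $g$ on the pentagons of $Y^+$. Here $\bar g$ is the mean of $g$.

Given a function on the pentagons of $Y$, pull it back to $Y^+$ and multiply it by $\det=\pm1$. The result has mean zero. Hence (2) gives, on $Y$,
$$\sum_{uv}|g(u)+g(v)|^2\ \ge\ \eta\sum_u|g(u)|^2.\tag{3}$$

### 2.2. The cover $X$

Let $X\to Y$ be the cover defined by the kernel of $\pi_1(Y)\to H_1(Y,\mathbb F_3)$, and let $\nu$ be the number of its pentagons. Property (1) holds for $X$ as well.

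We orient the pentagons of $\mathbb H^2$ in a $W$-invariant way, which orients those of $X$. Two adjacent pentagons are mirror images, so they induce the same orientation on their common edge. Let $T$ be the sum of all edges of $X$ with these orientations, and let $Z$ be the sum of all pentagons. Then
$$\partial Z=2T.$$
In particular $T$ is a cycle.

Put $\omega=e^{2\pi i/3}$. We shall make use of the map
$$\kappa:\mathbb C\to\mathbb C,\qquad \kappa(re^{i\theta})=re^{3i\theta}.$$
It is odd and $3$-Lipschitz, it preserves absolute values, and $\kappa(\omega z)=\kappa(z)$.

**Proposition 2.1.** *Every integral cellular cycle on $X$ which is homologous to $T$ has at least $\eta\nu/36$ edges in its support.*

*Proof.* We first show that (3) holds on $X$ with $\eta/9$ in place of $\eta$. The Hermitian form $\sum|f(u)+f(v)|^2$ is invariant under the deck group, which is abelian of exponent $3$. So its lowest eigenvalue has an eigenfunction $f$ which transforms by a character with values in $\{1,\omega,\omega^2\}$. Then $g=\kappa\circ f$ descends to $Y$. Moreover
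$$|g|=|f|,\qquad |g(u)+g(v)|\le3|f(u)+f(v)|.$$
Applying (3) to $g$ proves the claim.

Now let $b=\sum b(u)u$ be an integral $2$-chain, and let $\sigma(u)=\pm1$ be the sign of the odd integer $1+2b(u)$. The coefficient of the edge $uv$ in $T+\partial b$ is $1+b(u)+b(v)$. It is nonzero whenever $\sigma(u)=\sigma(v)$. The number of such edges is
$$\frac14\sum_{uv}|\sigma(u)+\sigma(v)|^2\ge\frac{\eta\nu}{36}.\qquad\square$$

## 3. Mapping the surface to Euclidean space

### 3.1. Twisted Laplacians

Consider the finite group of $1$-chains modulo boundaries,
$$J=C_1(Y,\mathbb F_3)/\partial C_2(Y,\mathbb F_3).$$
For $\xi\in J$ let $|\xi|$ be the least number of edges in the support of a representative. Since $Y$ has $5m/4$ edges, we have $|\xi|\le 5m/4$.

In this subsection the pentagons of $Y^+$ are oriented by a fixed orientation of $Y^+$. For $\gamma\in C_1(Y,\mathbb F_3)$ let $\gamma^+$ be its full preimage in $Y^+$. Let $\gamma(u,v)=-\gamma(v,u)$ be the coefficient in $\gamma^+$ of the edge $uv$, oriented as part of $\partial u$. Define a Hermitian operator $\Delta_\gamma$ on functions on the pentagons of $Y^+$ by
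$$\langle\Delta_\gamma f,f\rangle=\sum_{uv}\bigl|f(u)-\omega^{\gamma(u,v)}f(v)\bigr|^2 .$$
The boundary of a $2$-chain $b$ on $Y^+$ has coefficients $b(u)-b(v)$. Adding it to $\gamma^+$ conjugates $\Delta_\gamma$ by multiplication with $\omega^b$. So the spectrum depends only on the class $\xi$ of $\gamma$. Let $\lambda(\xi)$ be the lowest eigenvalue.

The next lemma is a rounding argument on an expander, in the spirit of [AKK].

**Lemma 3.1.** *For all $\xi\in J$ one has $c_1|\xi|\le m\lambda(\xi)\le6|\xi|$.*

*Proof.* For the upper bound take $f=1$ and a representative $\gamma$ of least support.

For the lower bound let $f$ be a lowest eigenfunction with $\sum|f(u)|^2=m$. Put $E=m\lambda(\xi)$ and $g=\kappa\circ f$. Then $\sum_{uv}|g(u)-g(v)|^2\le9E$, and (2) gives
$$\sum_u|g(u)-\bar g|^2\le9E/\eta.$$
If $9E/\eta\ge m/2$ we are done, since $|\xi|\le5m/4$. Otherwise $|\bar g|^2\ge1/2$. After multiplying $f$ by a constant of modulus one, we may assume that $\bar g$ is real and positive.

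Call $u$ *good* if $|g(u)-\bar g|<1/4$. At most $144E/\eta$ pentagons are not good. If $u$ is good, then $|g(u)|>0.45$ and $|\arg g(u)|<\pi/6$. Hence there is a unique $b(u)\in\mathbb F_3$ such that $f(u)$ makes an angle less than $\pi/18$ with $\omega^{b(u)}$. On the other pentagons put $b(u)=0$.

Suppose that $u,v$ are adjacent and good, and that $\gamma(u,v)\ne b(u)-b(v)$. Then $f(u)$ and $\omega^{\gamma(u,v)}f(v)$ make an obtuse angle, so this edge contributes more than $1/3$ to $E$. It follows that $\gamma^+-\partial b$ is supported on at most
$$5\cdot144E/\eta+3E$$
edges. Its image in $Y$ represents $2\xi=-\xi$. Hence $|\xi|\le(720/\eta+3)E$. $\square$

**Proposition 3.2.** *For large $p$ there is a map $\Phi$ from $J$ to a Euclidean space with*
$$c\min\{|\xi-\xi'|,\sqrt m\}\ \le\ \|\Phi(\xi)-\Phi(\xi')\|^2\ \le\ C|\xi-\xi'|.$$

*Proof.* Put $H_t(\xi)=\operatorname{tr}e^{-t\Delta_\gamma}$. The dual graph is $5$-regular, and expanding the exponential gives
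$$H_t(\xi)=e^{-5t}\sum_{k\ge0}\frac{t^k}{k!}\sum_{u_0,\dots,u_k=u_0}\omega^{\gamma(u_0,u_1)+\dots+\gamma(u_{k-1},u_k)},$$
where the inner sum runs over closed walks. Each summand of the inner sum is a character of $J$. So the real function $H_t$ is a nonnegative combination of characters. In particular $H_t(\xi)\le H_t(0)$.

Take $t=\sqrt m$ and $\varepsilon=me^{-\eta t/2}$. By (2),
$$1\le H_t(0)\le H_{t/2}(0)\le1+\varepsilon.$$
Moreover
$$e^{-t\lambda(\xi)}\le H_t(\xi)\le e^{-t\lambda(\xi)/2}H_{t/2}(\xi)\le(1+\varepsilon)e^{-t\lambda(\xi)/2}.$$
For $K=H_t/H_t(0)$ we obtain
$$1-e^{-t\lambda(\xi)/2}-\varepsilon\ \le\ 1-K(\xi)\ \le\ t\lambda(\xi)+\varepsilon .$$
Since $\varepsilon\sqrt m\to0$ and $K(0)=1$, Lemma 3.1 shows that for large $p$
$$c\min\{|\xi|,\sqrt m\}\le\sqrt m\,\bigl(1-K(\xi)\bigr)\le7|\xi|.$$
Write $K=\sum_\chi a_\chi\chi$ with $a_\chi\ge0$, and set $\Phi(\xi)=m^{1/4}\bigl(\sqrt{a_\chi}\,\chi(\xi)\bigr)_\chi$. Then
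$$\|\Phi(\xi)-\Phi(\xi')\|^2=2\sqrt m\,\bigl(1-K(\xi-\xi')\bigr).\qquad\square$$

### 3.2. The map on vertices

Let $V$ be the set of vertices of $X$, and let $d$ be the edge-path distance on $V$.

**Proposition 3.3.** *For large $p$ there are an integer $N_p\le Cp^{25}$ and a map $F:V\to\mathbb R^{N_p}$ with*
$$c_0\min\{d(x,x'),h\}\ \le\ \|F(x)-F(x')\|^2\ \le\ d(x,x').\tag{4}$$

*Proof.* Fix $x_0\in V$. For $x\in V$ choose an edge path from $x_0$ to $x$, project it to $Y$, and let $a(x)\in J$ be its class. By the definition of $X$, this Abel map $a$ is well defined and injective. Clearly $|a(x')-a(x)|\le d(x,x')$. We claim that equality holds if the left side is less than $h$.

Let $\gamma$ be a representative of $a(x')-a(x)$ of least support. Then $\partial\gamma=y'-y$, where $y,y'$ are the images of $x,x'$ in $Y$. The coefficients of $\partial\gamma$ sum to zero on each component of the support. So the support contains a simple path $\pi$ from $y$ to $y'$, which we take to be empty if $y=y'$.

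The cycle $\gamma-\pi$ is a combination of simple closed paths in the support of $\gamma$. These are contractible by (1), so $\gamma$ and $\pi$ have the same class in $J$. By the injectivity of $a$, the lift of $\pi$ starting at $x$ ends at $x'$. This proves the claim.

Since $h\le\sqrt m$, a multiple of $\Phi\circ a$ satisfies (4). By the Johnson–Lindenstrauss lemma [JL], any $q$ points of a Euclidean space can be mapped to dimension at most $C\log q$ while changing squared distances by a factor at most $2$. Here $q=|V|\le|J|\le3^{5m/4}$. It remains to rescale and to decrease $c_0$. $\square$

## 4. Filling areas

Extend $F$ linearly over the edges of $X$, and let $\Gamma_p=F_*T$. This is a polygonal integral cycle in $\mathbb R^{N_p}$.

**Proposition 4.1.** *For large $p$ one has $A(2\Gamma_p)\le3\nu$ and $A(\Gamma_p)\ge c\,\nu\log h$.*

*Proof.* The image of the boundary of a pentagon is filled by three triangles with sides at most $\sqrt2$. Each has area at most $1$. Since $\partial Z=2T$, this gives the first inequality.

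For the second we put
$$R=\sqrt{c_0h/12},\qquad \delta(z)=\operatorname{dist}(z,F(V)),\qquad U=\{\delta<R\}.$$

We first define a homomorphism $\Psi:H_1(U,\mathbb Z)\to H_1(X,\mathbb Z)$. The set $U$ is the union of the open balls $B_x$ of radius $R$ about the points $F(x)$. Hence it is homotopy equivalent to the nerve of this cover. If $B_x$ meets $B_{x'}$, then (4) gives $d(x,x')<h/3$. Map the corresponding edge of the nerve to a shortest edge path from $x$ to $x'$. By (1) this map extends over the triangles of the nerve, and so it induces $\Psi$.

Explicitly, suppose that a loop in $U$ is divided into arcs lying in $B_{x_1},\dots,B_{x_k}$. Then its image under $\Psi$ is obtained by joining $x_1,\dots,x_k,x_1$ by shortest edge paths. Since the images of the edges of $X$ have length at most $1$, we have $\Psi[\Gamma_p]=[T]$.

Now let $S$ be an integral current with $\partial S=\Gamma_p$, and let $S_r$ be its restriction to $\{\delta<r\}$. The support of $\Gamma_p$ lies in $\{\delta\le1/2\}$. By slicing [F1, 4.2.1], for almost every $r\in(1,R/3)$ the current
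$$T_r=\Gamma_p-\partial S_r$$
is an integral cycle supported in $\{\delta=r\}$, and
$$\int_1^{R/3}\mathbf M(T_r)\,dr\le\mathbf M(S).\tag{5}$$
Integral currents compute the homology of $U$, so $\Psi[T_r]=[T]$.

By [F1, 4.2.25], the cycle $T_r$ is a countable sum of closed Lipschitz curves in $\{\delta=r\}$ whose lengths add up to $\mathbf M(T_r)$. Cone each curve of length at most $r$ to one of its points. These cones lie in $\{\delta\le2r\}$ and have finite total mass. So the short curves contribute nothing to the class of $T_r$ in $U$.

Consider one of the finitely many remaining curves, of length $L>r$. Divide it into at most $2L/r$ arcs of length at most $r$. For the $j$-th arc choose $x_j\in V$ such that $F(x_j)$ is at distance $r$ from its initial point. Then the arc lies in $B_{x_j}$, and
$$\|F(x_j)-F(x_{j+1})\|\le3r<R.$$
By (4) we get $d(x_j,x_{j+1})\le9r^2/c_0$. Thus the image of the curve under $\Psi$ is represented by a closed edge path of length at most $18rL/c_0$.

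Summing over the curves, we represent $[T]$ by a cycle with at most $18r\,\mathbf M(T_r)/c_0$ edges. Proposition 2.1 now gives
$$\mathbf M(T_r)\ge\frac{c_0\eta}{648}\cdot\frac{\nu}{r}.$$
Inserting this in (5), we find
$$\mathbf M(S)\ge\frac{c_0\eta}{648}\,\nu\log\frac R3\ge c\,\nu\log h.\qquad\square$$

**Theorem 4.2.** *There is an absolute constant $C$ such that for every sufficiently large $N$ there is a smooth embedded closed connected curve $\Gamma\subset\mathbb R^N$ with*
$$A(2\Gamma)\le\frac{C}{\log\log N}\,A(\Gamma).$$
*In particular, the infimum of $A(2\Gamma)/A(\Gamma)$ over all such curves in all Euclidean spaces is $0$.*

*Proof.* Choose a prime $p\equiv1\pmod4$ between $N^{1/30}$ and $2N^{1/30}$. For large $N$ we have $N_p\le N$ and $\log h\ge c\log\log N$. By Proposition 4.1 the inequality holds for the cycle $\Gamma_p\subset\mathbb R^N$.

Write $\Gamma_p$ as a sum of closed polygons and connect these by segments traversed once in each direction. This gives a single closed polygon which defines the same current. Round its corners and put it in general position, which is possible since $N\ge3$. For any $\varepsilon>0$ we obtain in this way a smooth embedded closed curve $\Gamma$ with $A(\Gamma-\Gamma_p)<\varepsilon$. Then $|A(k\Gamma)-A(k\Gamma_p)|\le k\varepsilon$ for $k=1,2$, and it suffices to take $\varepsilon$ small. $\square$

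**Remarks.**

1. The best constant in R. Young's inequality satisfies $C_N\ge c\log\log N$. We do not know its true order of growth.
2. For every $k\ge0$ one has $|A((2k+1)\Gamma)-A(\Gamma)|\le kA(2\Gamma)$. So for our curves the sequence $A(\Gamma),A(2\Gamma),A(3\Gamma),\dots$ starts with an arbitrarily long oscillation. Its odd terms are close to $A(\Gamma)$, while its even terms are negligible in comparison.
3. It is a different question whether, for fixed $N$, the ratio $A(k\Gamma)/(kA(\Gamma))$ is bounded below uniformly in $k$; see [BM] and [Y2]. Our argument does not decide it.

## 5. Examples in flat tori

For a lattice $\Lambda\subset\mathbb R^n$ and a class $\alpha\in H_2(\mathbb R^n/\Lambda,\mathbb Z)=\bigwedge^2\Lambda$, let $M(\alpha)$ be the least mass of an integral cycle in $\alpha$.

Let $n=2g$ be large, and let $E$ be the standard symplectic form on $\mathbb R^n$, with orthonormal symplectic basis $e_1,f_1,\dots,e_g,f_g$. A random Lagrangian subspace of $\mathbb F_2^n$ contains a given nonzero vector with probability $1/(2^g+1)$. At most $2^{0.47n}$ vectors have weight at most $n/10$. Hence there is a Lagrangian subspace $D$ all of whose nonzero vectors have weight greater than $n/10$.

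Let $\Lambda\subset\mathbb Z^n$ be the preimage of $D$. Its nonzero vectors have length at least $2$, and those outside $2\mathbb Z^n$ have length greater than $\sqrt{n/10}$. The form $E/2$ is integral on $\Lambda$. It is unimodular, since $\Lambda$ has covolume $2^g$. Its inverse
$$\alpha=2\sum_{i=1}^g e_i\wedge f_i$$
is therefore an integral class. It is the minimal curve class of the principally polarized abelian variety $\mathbb C^g/\Lambda$.

**Theorem 5.1.** *For this class, $M(2\alpha)\le2n$ and $M(\alpha)\ge c\,n^{3/2}/(\log n)^2$.*

The idea that long periods obstruct small surfaces in the minimal class goes back to Buser and Sarnak [BS]. We combine it with the region growing method of Leighton and Rao [LR].

*Proof.* The class $2\alpha=\sum(2e_i)\wedge(2f_i)$ is represented by $g$ square tori of area $4$. This gives the first inequality.

Put $M=M(\alpha)$ and let $S$ be a minimizing cycle. By the monotonicity formula, $S$ has mass at least $\pi$ in every unit ball centred on its support. So a maximal $2$-separated subset $x_1,\dots,x_q$ of the support has $q\le M$. By polyhedral approximation [F1, 4.2.20], we can represent $\alpha$ by a piecewise linear map $f$ from a closed oriented surface $\Sigma$, possibly disconnected. We can arrange that $f$ has area at most $2M$ and that its image lies in the open balls of radius $3$ about the $x_j$. Lengths and areas on $\Sigma$ will be measured through $f$.

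Put
$$\ell=\sqrt n/7,\qquad \beta=\frac{2\log(1+2M)}{\ell-3},\qquad d_j=\operatorname{dist}(f(\cdot),x_j).$$
Starting with $\Sigma_1=\Sigma$, we define closed sets $\Sigma_j$ inductively. Let
$$v_j(r)=1+\operatorname{area}(\Sigma_j\cap\{d_j<r\}).$$
This function is nondecreasing, with values in $[1,1+2M]$. By the coarea formula, its derivative is almost everywhere at least the length of $\Sigma_j\cap\{d_j=r\}$. Hence there is $r_j\in(3,\ell)$ such that
$$G_j=\Sigma_j\cap\{d_j=r_j\}$$
is a finite graph of length at most $\beta v_j(r_j)$. Put $\Sigma_{j+1}=\Sigma_j\cap\{d_j\ge r_j\}$.

The set $\Sigma_{q+1}$ is empty. The graph $G=\bigcup G_j$ has length at most $\beta(2M+q)\le3\beta M$, and $f$ maps each component of $\Sigma\setminus G$ into a ball of radius $\ell$.

Since $2\ell<\sqrt{n/10}$, the cover $\mathbb R^n/2\mathbb Z^n\to\mathbb R^n/\Lambda$ is trivial over such a ball. Therefore $f^*\varphi$ vanishes on $\Sigma\setminus G$ for every
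$$\varphi\in\operatorname{Hom}(D,\mathbb F_2)\subset H^1(\mathbb R^n/\Lambda,\mathbb F_2).$$
The Poincaré dual of $f^*\varphi$ is then represented by a cycle in $G$, and $f$ maps this cycle to $\varphi\cap\alpha$. Cap product with $\alpha$ is injective modulo $2$, by unimodularity. It follows that
$$f_*:H_1(G,\mathbb F_2)\to\Lambda/2\Lambda$$
has rank at least $g$.

By adding $g$ suitable edges to a spanning forest of $G$, we find a subgraph with first Betti number $g$ on whose homology $f_*$ is injective. Each of its simple cycles has length at least $2$. By Bollobás and Szemerédi [BSz], a connected metric graph of length $L$ and first Betti number $b\ge1$ has a cycle of length at most $CL\log(b+1)/b$. Applying this to the components of our subgraph gives
$$3\beta M\ge c\,g/\log g.$$
Thus $M\log(1+2M)\ge c\,n^{3/2}/\log n$, which implies the second inequality. $\square$
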